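\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\noise}{\mathsf{T}}
\newcommand{\GOE}{\mathsf{GOE}}
\newcommand{\SOS}{\mathsf{SOS}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
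\newcommand{\eps}{\varepsilon}

\title{Exponential Semidefinite Lower Bounds for\\ Non-Negative Principal Component Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bandeira, Kunisky, and Wein (2020) showed that the basic semidefinite programming (SDP) relaxation of maximizing $x^\top Wx$ over non-negative unit vectors has value tending to the spectral bound $2$ when $W$ is drawn from the Gaussian orthogonal ensemble, although the true optimum tends to $\sqrt2$. They asked whether this persists for sum-of-squares relaxations of constant degree. We prove that it persists for \emph{every} SDP relaxation of size $e^{o(n)}$, and that this range of sizes is optimal. In particular, the value of the degree-$D$ sum-of-squares relaxation tends to $2$ if and only if $D=o(n)$. The same lower bounds hold for the Sherrington--Kirkpatrick Hamiltonian. The main tool is an approximation theorem: after any constant amount of noise, a positive semidefinite matrix-valued function on the hypercube, of subexponential dimension, is exponentially close to the square of a matrix polynomial of small linear degree.
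\end{abstract}

\section{Introduction}

Principal component analysis (PCA) becomes a hard optimization problem once the component is required to have some structure. A basic example is \emph{non-negative PCA}, studied by Montanari and Richard \cite{MR}, which asks for
\[
\lambda^+(W):=\max_{x\in\cX^+}x^\top Wx,\qquad \cX^+:=\{x\in\RR^n:\|x\|=1,\ x\ge0\}.
\]
We consider the null model $W\sim\GOE(n)$. That is, $W=(G+G^\top)/\sqrt{2n}$ for an $n\times n$ matrix $G$ of independent standard Gaussians. Then $\lambda_{\max}(W)\to2$, while $\lambda^+(W)\to\sqrt2$, and a nearly optimal $x$ can be found efficiently \cite{MR}. We say that an event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

Certifying an upper bound on $\lambda^+(W)$ appears to be much harder than finding a good $x$. The main theorem of Bandeira, Kunisky, and Wein shows that the most natural convex relaxation gains nothing over the largest eigenvalue.

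\begin{proposition}[\cite{BKW20}]\label{prop:bkw}
For $W\sim\GOE(n)$, the maximum of $\la W,X\ra$ over entrywise non-negative $X\succeq0$ with $\Tr X=1$ converges to $2$ in probability.
\end{proposition}

That program is the first level of the sum-of-squares (SoS) hierarchy. For $D\ge2$, let $\SOS_D(W)$ be the supremum of $\pE[x^\top Wx]$ over linear functionals $\pE$ on polynomials of degree at most $D$ such that
\begin{equation}\label{eq:sos}
\pE[1]=1,\qquad \pE[(\|x\|^2-1)q]=0,\qquad \pE\Big[q^2\prod_{i\in S}x_i\Big]\ge0
\end{equation}
for all polynomials $q$ and sets $S\subseteq[n]$ for which the argument has degree at most $D$. We allow all products of the constraints $x_i\ge0$, so lower bounds on $\SOS_D$ also apply to formulations that allow fewer.

The authors of \cite{BKW20} conjectured that no algorithm running in time $\exp(O(n^{1-\eta}))$ certifies $\lambda^+(W)\le2-\eps$, and gave evidence from the low-degree polynomial method. They left open whether Proposition~\ref{prop:bkw} extends to higher constant degrees of SoS. We answer the following two questions.
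\begin{enumerate}
\item For which $D=D(n)$ does $\SOS_D(W)\to2$ in probability?
\end{enumerate}
The answer is \emph{exactly when $D=o(n)$} (Corollary~\ref{cor:sos}).
\begin{enumerate}
\item[2.] How large must an arbitrary semidefinite relaxation of $\lambda^+$ be to certify $\lambda^+(W)\le2-\eps$?
\end{enumerate}
Size $e^{c(\eps)n}$ is necessary (Theorem~\ref{thm:main}). Conversely, for every $c>0$, size $e^{cn}$ suffices for some $\eps>0$ (Theorem~\ref{thm:upper}). Thus the conjecture of \cite{BKW20} holds unconditionally for semidefinite relaxations, with size in place of running time and with $e^{o(n)}$ in place of $\exp(O(n^{1-\eta}))$. For general algorithms it remains open.

We know of no earlier lower bound for non-negative PCA beyond Proposition~\ref{prop:bkw}. More is known for the Sherrington--Kirkpatrick problem, in which $\cX^+$ is replaced by $\cX^{\pm}:=\{\pm1/\sqrt n\}^n$. There SoS was shown to have value $2-o(1)$ at degree $2$ \cite{MS}, at degree $4$ \cite{KB,MRX}, and at degree $n^\delta$ for a small constant $\delta>0$ \cite{GJJPR}. Our lower bound also holds for $\cX^\pm$, and extends this to all degrees $o(n)$.

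Our strategy combines several existing ideas. Lee, Raghavendra, and Steurer \cite{LRS} bounded the size of general SDP relaxations in the worst case by approximating positive semidefinite factors by low-degree squares. Brown-Cohen and Raghavendra \cite{BR} used pseudocalibration \cite{BHKKMP} to bound the size of linear programs refuting random constraint satisfaction problems. The reduction from the GOE to a negatively spiked Wishart model is due to \cite{BKW19}, and its use with a centered sparse spike to \cite{BKW20}. Very recently, exponential lower bounds on semidefinite formulations were obtained for the perfect matching polytope \cite{OAI} and for constraint satisfaction problems \cite{KL}; see also \cite{BI}. We use none of these three works. We have not compared our proofs with theirs, so their tools may overlap with our Theorem~\ref{thm:approx}.

\subsection{Organization}

Section~\ref{sec:lower} states the lower bound and derives it from an approximation theorem for matrix-valued functions. Section~\ref{sec:approx} proves the approximation theorem. Section~\ref{sec:upper} shows that SoS of any linear degree improves on the spectral bound.

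\section{Lower Bound on Semidefinite Relaxations}\label{sec:lower}

Write $\mathbb S_+^N$ for the cone of $N\times N$ positive semidefinite matrices. We use the standard model of extended formulations, in which the feasible region depends on $n$ and the instance enters through the objective.

\begin{definition}[Semidefinite relaxation]
Let $\cX$ be a set of unit vectors in $\RR^n$. A \emph{relaxation of $\cX$ of size $N$} is a set $\cK$ of symmetric $n\times n$ matrices that contains $\{xx^\top:x\in\cX\}$ and is an affine image of $\mathcal L\cap\mathbb S_+^N$ for some affine subspace $\mathcal L$. Its value is $\val_\cK(W):=\sup_{X\in\cK}\la W,X\ra$. It is \emph{normalized} if every $X\in\cK$ satisfies $X\succeq0$ and $\Tr X=1$.
\end{definition}

Imposing normalization adds at most $n$ to the size and can only decrease the value. It also gives $\val_\cK(W)\le\lambda_{\max}(W)$.

\begin{theorem}\label{thm:main}
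For every $\eps>0$ there are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$. If $\cK$ is a relaxation of $\cX^+$ or of $\cX^\pm$ of size at most $e^{cn}$, and $W\sim\GOE(n)$, then
\[
\PP[\val_\cK(W)\ge2-\eps]\ge1-e^{-cn}.
\]
\end{theorem}

\begin{corollary}\label{cor:sos}
For every $\eps>0$ there is $c>0$ such that $\SOS_{\lfloor cn\rfloor}(W)\ge2-\eps$ with probability at least $1-e^{-cn}$ for large $n$. Moreover, $\SOS_{D(n)}(W)\to2$ in probability if and only if $D(n)=o(n)$.
\end{corollary}

\begin{proof}
The matrices $\pE[xx^\top]$ arising from \eqref{eq:sos} form a normalized relaxation of $\cX^+$. It has one localizing matrix for each $S$ with $|S|\le D$, so its size is at most $\binom{n+D}{D}^2$. For $D\le\gamma n$ this is $\exp(O(\gamma\log(1/\gamma))n)$. Theorem~\ref{thm:main} gives the first claim and the ``if'' direction. The ``only if'' direction is Theorem~\ref{thm:upper}.
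\end{proof}

The same count gives the lower bound for SoS over $\cX^\pm$.

We now state our main tool. For a function $Q$ on $\{\pm1\}^M$, let $\noise_\rho Q(z)$ be the expectation of $Q$ after each bit of $z$ is flipped independently with probability $(1-\rho)/2$. A \emph{degree-$d$ square} is a function $z\mapsto R(z)R(z)^\top$, where $R$ is a matrix, with any finite number of columns, of polynomials of degree at most $d$.

\begin{theorem}[Approximation by low-degree squares]\label{thm:approx}
For all $\rho,\eta\in(0,1)$ there are $c_0>0$ and $M_0$ with the following property. Let $M\ge M_0$ and $N\le e^{c_0M}$, and let $Q:\{\pm1\}^M\to\mathbb S_+^N$ satisfy $\Tr Q(z)\le1$ for all $z$. Then there is a degree-$\eta M$ square $S$ such that, for uniform $z$,
\[
\big(\EE_z\|\noise_\rho Q(z)-S(z)\|_F^2\big)^{1/2}\le e^{-c_0M}.
\]
\end{theorem}

We apply it to show that a small relaxation cannot certify that $\cX$ is far from the kernel of a wide Gaussian matrix.

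\begin{proposition}\label{prop:wishart}
For all $\alpha,\delta\in(0,1)$ there is $c>0$ such that the following holds for large $n$. Let $\cK$ be a normalized relaxation of $\cX^+$ or $\cX^\pm$ of size $N\le e^{cn}$. Let $m=\lfloor(1-\delta)n\rfloor$, and let $Y\in\RR^{m\times n}$ have independent standard Gaussian entries. With probability at least $1-e^{-\alpha^2n/2}$, some $X\in\cK$ has $\la Y^\top Y,X\ra<9\alpha^2n$.
\end{proposition}

Throughout we use the semicircle law, the convergence of the extreme GOE eigenvalues to $\pm2$, and two standard Gaussian facts \cite{AGZ,Ver}. An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean or median by $t$ with probability at most $e^{-t^2/2L^2}$. The singular values of a standard Gaussian $a\times b$ matrix with $a\ge b$ lie in $[\sqrt a-\sqrt b-t,\sqrt a+\sqrt b+t]$, each bound failing with probability at most $e^{-t^2/2}$.

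\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<1$ and that $\cK$ is normalized. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $W$. Choose $\delta$ so small that $\lambda_{m+1}\ge2-\eps/4$ with high probability, and put $\alpha=\delta\sqrt\eps/50$.

The span of the bottom $m$ eigenvectors of $W$ is uniformly distributed. As in \cite{BKW19}, we may therefore couple $W$ with $Y$ so that this span is the row space of $Y$. Let $\Pi$ be the projector onto it. With high probability $\lambda_{m+1}-\lambda_1\le5$ and the least singular value of $Y$ is at least $\delta\sqrt n/3$. Then
\[
W\succeq(2-\eps/4)\Id-5\Pi\succeq(2-\eps/4)\Id-\frac{45}{\delta^2n}Y^\top Y.
\]
By Proposition~\ref{prop:wishart}, with high probability (uniformly in $\cK$),
\[
\val_\cK(W)\ge2-\eps/4-405\alpha^2/\delta^2\ge2-\eps/2.
\]
So the median of $\val_\cK(W)$ is at least $2-\eps/2$ for large $n$. Since $\cK$ is normalized, $\val_\cK(W)$ is a $\sqrt{2/n}$-Lipschitz function of $G$. Hence $\PP[\val_\cK(W)<2-\eps]\le e^{-\eps^2n/16}$.
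\end{proof}

\subsection{A Planted Model with Linearly Many Bits}

Theorem~\ref{thm:approx} is useful to us only for $M=O(n)$, while $Y$ has order $n^2$ entries. We therefore draw each row of $Y$ from a random list of constant length, and apply the theorem to the bits that index the lists.

Fix $\beta\in(0,1)$ and let $k=\lceil\beta n\rceil$. For a $k$-subset $I\subseteq[n]$ define the unit vector
\[
u_I:=\frac{\one_I-(k/n)\one}{\sqrt{k(1-k/n)}}.
\]
Below, $I$ and $I'$ are independent uniform $k$-subsets. Fix $B=2^r$, and let $g=(g_{j,b})$ consist of independent standard Gaussian vectors in $\RR^n$, for $j\in[m]$ and $b\in\{\pm1\}^r$. For $z=(z_1,\dots,z_m)\in(\{\pm1\}^r)^m$, let $Y_z$ be the matrix with rows $g_{j,z_j}$. For each fixed $z$ it is a standard Gaussian matrix.

The planted choice $z^I$ takes from each list the vector most nearly orthogonal to $u_I$:
\[
z^I_j:=\operatorname*{arg\,min}_b|\la g_{j,b},u_I\ra|.
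\]
Its likelihood ratio, truncated to $d$ blocks, is
\[
L_I(z):=\sum_{J\subseteq[m],\,|J|\le d}\ \prod_{j\in J}\big(B\,\one\{z_j=z^I_j\}-1\big).
\]
Without truncation this sum would be $B^m\one\{z=z^I\}$, and each factor has mean zero. Therefore, for uniform $z$,
\begin{equation}\label{eq:reproduce}
\EE_z[L_I(z)f(z)]=f(z^I)\quad\text{if $f$ is a sum of functions of at most $d$ blocks each,}
\end{equation}
and $\EE_zL_I^2\le\Omega_d:=B^d\sum_{i\le d}\binom mi$. The next bound follows the pattern of the low-degree calculation in \cite{BKW19}.

\begin{lemma}\label{lem:ldlr}
Suppose $B\ge2/\delta$. Then $\EE_{g,z}[L_IL_{I'}]\ge0$ for all $I,I'$. There is $\zeta=\zeta(\beta,\delta,B)>0$ such that, if $n$ is large and $\Omega_d\le e^{\zeta n}$, then $\EE_{I,I'}\EE_{g,z}[L_IL_{I'}]\le4(n+1)^2$.
\end{lemma}

\begin{proof}
Let $t=\la u_I,u_{I'}\ra$. By orthogonality and independence of the lists,
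\[
\EE_{g,z}[L_IL_{I'}]=\sum_{i\le d}\binom mi\psi(t)^i,\qquad \psi(t):=B\,\PP[z_1^I=z_1^{I'}]-1.
\]
For a standard Gaussian $\gamma\in\RR^B$, let $f_b(\gamma)$ indicate that $|\gamma_b|$ is the smallest of the $|\gamma_{b'}|$. Expanding in Hermite polynomials gives $1+\psi(t)=\sum_ew_et^e$, where $w_e=B\sum_b\|f_b^{=e}\|_2^2$. Here $w_0=1$ and $\sum_ew_e=B$.

Each $f_b$ is even in every coordinate. So $w_e=0$ for odd $e$, and only the polynomials $(\gamma_{b'}^2-1)/\sqrt2$ contribute to $w_2$. Put $\sigma=1-\EE\min_b\gamma_b^2\in[0,1]$. By symmetry and $\sum_bf_b=1$, the quantity $\EE[f_b(\gamma_{b'}^2-1)]$ equals $-\sigma/B$ for $b'=b$ and $\sigma/(B(B-1))$ otherwise. Hence $w_2=\sigma^2B/(2(B-1))$, and
\[
0\le\psi(t)\le B,\qquad m\psi(t)\le\tfrac n2(1-\delta/2)t^2+nBt^4.
\]

Next, fix $I$. The indicator of $I'$ is a vector $\xi$ of independent Bernoulli$(k/n)$ variables, conditioned on the event $\sum_i\xi_i=k$, which has probability at least $1/(n+1)$. On this event
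\[
t=\sum_i\frac{(u_I)_i(\xi_i-k/n)}{\sqrt{k(1-k/n)}}.
\]
Before conditioning, this sum has variance $1/n$ and independent centered terms of size $O_\beta(1/n)$. By Bernstein's inequality there is $v_0>0$, which we may take with $Bv_0^2\le\delta/8$, such that
\[
\PP[|t|\ge v]\le2(n+1)\exp\big(-\tfrac n2(1-\delta/4)v^2\big)\qquad(0\le v\le v_0).
\]
For $|t|\le v_0$ we have $\EE_{g,z}[L_IL_{I'}]\le e^{m\psi(t)}\le\exp(\frac n2(1-\delta/4)t^2)$. Since $t$ takes at most $n+1$ values, this range contributes at most $2(n+1)^2$. The range $|t|>v_0$ contributes at most $2(n+1)e^{-nv_0^2/4}\Omega_d$. Take $\zeta=v_0^2/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wishart}}

\emph{Parameters.} For $\cX^+$, take $\beta=\alpha^2/16$ and $x_I=\one_I/\sqrt k$, so that $\la x_I,u_I\ra^2=1-k/n$. For $\cX^\pm$, take $\beta=1/2$ and $x_I=(2\one_I-\one)/\sqrt n$, so that $\la x_I,u_I\ra^2\to1$. In both cases $x_I$ is feasible and $\la x_I,u_I\ra^2\ge1-\alpha^2/8$ for large $n$. Now choose, in order:
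\begin{itemize}
\item $B=2^r\ge2/\delta$ such that $\EE\min_b\gamma_b^2\le\alpha^2/8$ for a standard Gaussian $\gamma\in\RR^B$;
\item $\rho\in(0,1)$ such that $rB(1-\rho)\le\alpha^2/8$;
\item $\eta\in(0,1)$ such that $d=\lfloor\eta m\rfloor$ satisfies $\Omega_d\le\exp(\min\{\zeta,\alpha^2/8\}n)$;
\item $c_0$ from Theorem~\ref{thm:approx} for $\rho$ and $\eta/(2r)$, and $c=c_0(1-\delta)/2$.
\end{itemize}

The function $h(Y)=\inf_{X\in\cK}\|YX^{1/2}\|_F$ is $1$-Lipschitz. By concentration, it suffices to show that its median is at most $2\alpha\sqrt n$. Suppose not. Then the set
\[
\cG:=\{Y:h(Y)\ge\alpha\sqrt n,\ \|Y\|\le3\sqrt n\}
\]
satisfies $\PP[Y\notin\cG]\le2e^{-\alpha^2n/2}$. Put $f_I(Y):=\|Yx_I\|^2/n-\alpha^2$.

\medskip\noindent
\emph{Factorization.} We first recall the standard factorization of slacks \cite{GPT,LRS}. Restrict all matrices in $\mathcal L\cap\mathbb S_+^N$ to the range of a relative interior point, so that this set contains a positive definite matrix. By strong duality, any affine function that is non-negative on this set has the form $Z\mapsto\la Q_0,Z\ra+q_0$ on it, with $Q_0\succeq0$ and $q_0\ge0$.

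For $Y\in\cG$, the function $X\mapsto\la Y^\top Y,X\ra/n-\alpha^2$ is non-negative on $\cK$. Fixing a preimage of each $x_Ix_I^\top$, we obtain positive semidefinite matrices $P_I$ and $Q(Y)$ of dimension at most $N+1$ with
\[
f_I(Y)=\la P_I,Q(Y)\ra\qquad(Y\in\cG).
\]
Restricting to the range of $\EE_IP_I$ and changing basis, we may assume $\EE_IP_I=\Id$. Then $\Tr Q(Y)=\EE_If_I(Y)\le9$. By Markov's inequality, the family $\cI=\{I:\Tr P_I\le2(N+1)\}$ has probability at least $1/2$. Set $Q(Y)=0$ for $Y\notin\cG$.

\medskip\noindent
\emph{Positivity.} Define $\Lambda(z):=\EE_I[\one_\cI(I)L_I(z)P_I]$. By Lemma~\ref{lem:ldlr},
\begin{equation}\label{eq:Lambda}
\EE_{g,z}\|\Lambda(z)\|_F^2\le16(N+1)^2(n+1)^2.
\end{equation}
Fix $g$ and apply Theorem~\ref{thm:approx} to $z\mapsto Q(Y_z)/9$, with $M=rm$. This gives a positive semidefinite $S(z)$, with entries of degree at most $d$, within $9e^{-c_0rm}$ of $\noise_\rho[Q(Y_z)]$ in $L^2$. By \eqref{eq:reproduce},
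\[
\EE_z\la\Lambda(z),S(z)\ra=\EE_I\big[\one_\cI(I)\la P_I,S(z^I)\ra\big]\ge0.
\]
By Cauchy--Schwarz it follows that, for each $g$,
\[
\EE_I\Big[\one_\cI(I)\,\EE_z\big[L_I(z)\,\noise_\rho[(f_I\one_\cG)(Y_z)]\big]\Big]\ge-9e^{-c_0rm}\big(\EE_z\|\Lambda(z)\|_F^2\big)^{1/2}.
\]
Both sides are measurable in $g$. By \eqref{eq:Lambda} and the choice of $c$, the expectation of the right side is $-o(1)$.

We can remove the factor $\one_\cG$. Indeed, $\noise_\rho$ is an $L^2$ contraction and $\EE f_I(Y)^4=O(1)$, so doing this changes the expectation of the left side by at most
\[
\Omega_d^{1/2}\,\max_I(\EE f_I(Y)^4)^{1/4}\,\PP[Y\notin\cG]^{1/4}=O(e^{-\alpha^2n/16}).
\]
The function $\noise_\rho[f_I(Y_z)]$ is a sum of functions of one block each, so \eqref{eq:reproduce} applies to it. Writing $\tilde z^I$ for the noisy copy of $z^I$, we conclude that
\begin{equation}\label{eq:contra}
\EE_I\big[\one_\cI(I)\,\EE f_I(Y_{\tilde z^I})\big]\ge-o(1).
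\end{equation}

\medskip\noindent
\emph{The planted value.} Fix $I$, let $\gamma_b=\la g_{1,b},u_I\ra$, and let $b^*=\tilde z^I_1$. The components of the $g_{1,b}$ orthogonal to $u_I$ are independent of $(\gamma,b^*)$. The event $b^*\ne z^I_1$ is independent of $g$ and has probability at most $r(1-\rho)$. Hence
\[
\EE\la g_{1,b^*},x_I\ra^2\le\big(1-\la x_I,u_I\ra^2\big)+\EE\min_b\gamma_b^2+r(1-\rho)B\le\frac{3\alpha^2}8.
\]
The same holds for every row, so $\EE f_I(Y_{\tilde z^I})\le-\alpha^2/2$. The left side of \eqref{eq:contra} is then at most $-\alpha^2/4$, a contradiction for large $n$. \qed

\section{Approximation by Low-Degree Squares}\label{sec:approx}

In this section we prove Theorem~\ref{thm:approx}. We split the noisy observation of $z$ into a bounded number of weak observations. The posterior laws of $z$ then form a martingale of product measures, as in stochastic localization \cite{CE}. We show that undoing one weak observation multiplies the degree of a square by a constant, up to an exponentially small error. This follows from a one-bit inequality for a Schatten norm with exponent close to $1$, which tensorizes in the manner of Bonami's inequality.

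Throughout, $s\in(0,1/2]$ and $p=1+s$. We use the L\"owner--Heinz theorem: on positive definite operators, $x\mapsto x^s$ preserves the semidefinite order and $x\mapsto x^{s-1}$ reverses it.

\subsection{A Distance Between Positive Semidefinite Matrices}

For $F,G\succeq0$, let $\mathcal M_{F,G}$ be the positive semidefinite operator $Z\mapsto FZ+ZG$ on matrices. Define
\[
\|Z\|_{F,G}^2:=\lim_{t\downarrow0}\la Z,(\mathcal M_{F,G}+t)^{s-1}Z\ra\in[0,\infty],\qquad D(F,G):=\|F-G\|_{F,G}.
\]
The quantity $\|\cdot\|_{F,G}$ satisfies the triangle inequality. By L\"owner--Heinz, for $0<\lambda\le1$,
\begin{equation}\label{eq:mono}
F\succeq\lambda F',\quad G\succeq\lambda G'\quad\Longrightarrow\quad\|Z\|_{F,G}^2\le\lambda^{-1}\|Z\|_{F',G'}^2.
\end{equation}

\begin{lemma}\label{lem:D}
The function $D$ is symmetric and has the following properties.
\begin{enumerate}
\item[(a)] $D(F_0,F_3)^2\le27\sum_{i=1}^3D(F_{i-1},F_i)^2$.
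\item[(b)] $\Tr\big(G^s(F^{1/2}-G^{1/2})^2\big)\le D(F,G)^2$.
\item[(c)] $\Tr F^p-\Tr G^p-p\Tr(G^s(F-G))\ge\frac s2D(F,G)^2$.
\item[(d)] If $R=U+E$, $R^\top R\preceq2\Gamma$ and $U^\top U\preceq\Gamma$, then $D(RR^\top,UU^\top)^2\le5\Tr(\Gamma^sE^\top E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\alpha_i,u_i)$ and $(\beta_j,v_j)$ be the eigenpairs of $F$ and $G$, and put $\omega_{ij}=\la u_i,v_j\ra^2$. (These are the Nussbaum--Szko{\l}a weights \cite{NS}.) For all functions $f_1,f_2$ we have $\Tr(f_1(F)f_2(G))=\sum\omega_{ij}f_1(\alpha_i)f_2(\beta_j)$. Also
\[
D(F,G)^2=\sum_{i,j}\omega_{ij}(\alpha_i-\beta_j)^2(\alpha_i+\beta_j)^{s-1},
\]
where terms with $\alpha_i=\beta_j=0$ vanish. This gives symmetry and reduces (a)--(c) to scalar inequalities.

For $t\in[0,1]$ we have $(1-t)/2\le1-t^{p/2}\le1-t$ and $1/2\le(1+t)^{s-1}\le1$. By homogeneity,
\[
\tfrac12D(F,G)\le\|F^{p/2}-G^{p/2}\|_F\le\sqrt2\,D(F,G),
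\]
and (a) follows from the triangle inequality for the Frobenius norm. Part (b) follows from $\beta^s(\sqrt\alpha-\sqrt\beta)^2\le(\alpha-\beta)^2(\alpha+\beta)^{s-1}$. Part (c) follows from Taylor's theorem, since $(x^p)''\ge s(\alpha+\beta)^{s-1}$ between $\alpha$ and $\beta$.

For (d), put $F=RR^\top$ and $G=UU^\top$, so that $F-G=RE^\top+EU^\top$. By \eqref{eq:mono},
\begin{align*}
D(F,G)&\le\|RE^\top\|_{F,0}+\|EU^\top\|_{0,G}\\
&=\big(\Tr((R^\top R)^sE^\top E)\big)^{1/2}+\big(\Tr((U^\top U)^sE^\top E)\big)^{1/2}.
\end{align*}
Now use L\"owner--Heinz and $(2^{s/2}+1)^2\le5$.
\end{proof}

\subsection{The One-Bit Inequality}

Fix $\kappa\in(0,1/2)$ and define the constants
\[
K=\sqrt{2/\kappa},\qquad\theta=18K,\qquad\theta'=600\,\theta^2K^2,\qquad c_1=\frac{\kappa}{30\,\theta}.
\]
For $|a|\le1-\kappa$, let $\mu_a(z)=(1+az)/2$ be the law on $\{\pm1\}$ with mean $a$, and let $\chi_a(z)=(z-a)/\sqrt{1-a^2}$. Then $\mu_a(z)\ge K^{-2}$ and $|\chi_a(z)|\le K$. Define vectors in $\RR^2$ by
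\[
\phi_a(z)=\big(1,\ \theta^{-1/2}\chi_a(z)\big)^\top,\qquad\phi'_a(z)=\big(1,\ \theta'^{-1/2}\chi_a(z)\big)^\top.
\]
For a matrix $\tau$ on a tensor product $V\otimes\RR^N$ and a vector $\phi\in V$, write $\tau[\phi]:=(\phi\otimes\Id)^\top\tau(\phi\otimes\Id)$.

A weak observation moves the mean from $a$ to $a+wh$, where $w$ is a uniform sign. The conditional law of $w$ given $z$ is
\[
\pi_w(z):=\frac{\mu_{a+wh}(z)}{2\mu_a(z)}=\frac12\Big(1+\frac{whz}{1+az}\Big).
\]

\begin{lemma}\label{lem:bit}
Let $0\le h\le c_1\sqrt s$ and $|a|+h\le1-\kappa$. For all $\tau_+,\tau_-\succeq0$ on $\RR^2\otimes\RR^N$, there is $\tau\succeq0$ on the same space such that
\[
\tau[\phi_a(z)]=\sum_w\pi_w(z)\,\tau_w[\phi'_{a+wh}(z)]\quad(z=\pm1),\qquad\Tr\tau^p\le(1+2^{-1/s})\,\EE_w\Tr\tau_w^p.
\]
\end{lemma}

\begin{proof}
Write $\tau_w=\binom{U_w}{V_w}\binom{U_w}{V_w}^\top$ and put $\Gamma_w=U_w^\top U_w+V_w^\top V_w$. Define
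\[
R_w(z)=U_w+\theta'^{-1/2}\chi_{a+wh}(z)V_w,\qquad F_w(z)=R_w(z)R_w(z)^\top,\qquad G_w=U_wU_w^\top,
\]
and the averages
\[
F(z)=\sum_w\pi_w(z)F_w(z),\qquad H(z)=\sum_w\pi_w(z)G_w,\qquad G=\EE_wG_w,\qquad A=\EE_{z\sim\mu_a}F(z).
\]
The function to be represented is $F$. Note that $A=G+Z$, where $Z=\EE_wV_wV_w^\top/\theta'$.

\medskip\noindent
\emph{The available gain.} Let
\[
\Delta_1=\EE_w\Tr(\Gamma_w^sV_w^\top V_w),\qquad\Delta_2=\EE_w\Tr G_w^p-\Tr G^p.
\]
We have $\Tr\tau_w^p=\Tr\Gamma_w^p$ and $\Gamma_w^s\succeq(U_w^\top U_w)^s$. Therefore
\begin{equation}\label{eq:gain}
\EE_w\Tr\tau_w^p\ge\Tr G^p+\Delta_1+\Delta_2.
\end{equation}
Similarly, $\Gamma_w^s\succeq(V_w^\top V_w)^s$ and convexity give $\Tr Z^p\le\Delta_1/\theta'$. Averaging Lemma~\ref{lem:D}(c) over $w$ gives $\Delta_2\ge\frac s4D(G_+,G)^2$.

\medskip\noindent
\emph{The construction.} Write $F(z)^{1/2}=X_0+\chi_a(z)X_1$ with $X_0,X_1$ symmetric, and set
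\[
\tau=\binom{X_0}{\sqrt\theta X_1}\binom{X_0}{\sqrt\theta X_1}^{\!\top}.
\]
Then $\tau[\phi_a(z)]=F(z)$ and $X_0^2+X_1^2=A$. The nonzero eigenvalues of $\tau$ are those of $A+(\theta-1)X_1^2$, and this matrix is $\preceq\theta A$. By Lemma~\ref{lem:D}(c) and L\"owner--Heinz,
\[
\Tr\tau^p\le\Tr A^p+p(\theta-1)\theta^s\Tr(A^sX_1^2).
\]
Moreover $X_1^2\preceq\EE_{z\sim\mu_a}(F(z)^{1/2}-A^{1/2})^2$. So Lemma~\ref{lem:D}(b) gives
\begin{equation}\label{eq:cost}
\Tr\tau^p\le\Tr A^p+2\theta^2\max_zD(F(z),A)^2.
\end{equation}

\medskip\noindent
\emph{The second term of \eqref{eq:cost}.} We pass from $F(z)$ to $H(z)$, then to $G$, then to $A$. First, the triangle inequality and \eqref{eq:mono} give
\[
D(F(z),H(z))\le\sum_w\pi_w(z)^{1/2}D(F_w(z),G_w).
\]
Since $K^2\le\theta'$, we have $R_w(z)^\top R_w(z)\preceq2\Gamma_w$. By Cauchy--Schwarz and Lemma~\ref{lem:D}(d),
\[
D(F(z),H(z))^2\le10K^2\Delta_1/\theta'.
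\]
Second, $H(z)-G=(2\pi_+(z)-1)(G_+-G)$ and $|2\pi_+(z)-1|\le h/\kappa\le1/2$. In particular $H(z)\succeq G_+/4$. By \eqref{eq:mono},
\[
D(H(z),G)^2\le\frac{4h^2}{\kappa^2}D(G_+,G)^2\le\frac{16c_1^2}{\kappa^2}\Delta_2.
\]
Third, $A\succeq Z$, so $D(A,G)^2\le\|Z\|_{Z,0}^2=\Tr Z^p\le\Delta_1/\theta'$. Lemma~\ref{lem:D}(a) now gives
\[
2\theta^2D(F(z),A)^2\le\frac{54\theta^2(10K^2+1)}{\theta'}\Delta_1+\frac{864}{900}\Delta_2.
\]

\medskip\noindent
\emph{The first term of \eqref{eq:cost}.} By Lemma~\ref{lem:D}(c) and Young's inequality with exponents $p$ and $p/s$,
\[
\Tr A^p-\Tr G^p\le p\Tr(A^sZ)\le2^p\Tr Z^p+s2^{-p/s}\Tr A^p\le\frac{3\Delta_1}{\theta'}+\frac{2^{-1/s}}4\Tr A^p.
\]
Thus $\Tr A^p\le(1+2^{-1/s})(\Tr G^p+3\Delta_1/\theta')$. Since $3+54\theta^2(10K^2+1)\le\theta'$, we obtain $\Tr\tau^p\le(1+2^{-1/s})(\Tr G^p+\Delta_1+\Delta_2)$. Now apply \eqref{eq:gain}.
\end{proof}

\subsection{One Round of Weak Observations}

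For $a\in[-1+\kappa,1-\kappa]^M$, let $\mu_a$ be the product of the $\mu_{a_i}$. The functions $\chi_{a,J}(z)=\prod_{i\in J}\chi_{a_i}(z_i)$, for $J\subseteq[M]$, form an orthonormal basis. A matrix-valued function $R=\sum_J\chi_{a,J}R_J$ has degree at most $d$ exactly when $R_J=0$ for $|J|>d$. Norms in $L^q(\mu_a)$ are taken with respect to the Frobenius norm.

We use the $(2,4)$-hypercontractive inequality for product measures whose factors have all atoms of mass at least $K^{-2}$ \cite[Chapter 10]{OD}:
\begin{equation}\label{eq:hyper}
\|R\|_{L^4(\mu_a)}^2\le\sum_J(3K)^{|J|}\|R_J\|_F^2.
\end{equation}
The matrix case follows from the scalar case by applying the triangle inequality in $L^2$ to the sum of the squared entries.

\begin{lemma}\label{lem:round}
There is $C=C(\kappa)\ge2$ with the following property. Let $a,h\in\RR^M$ satisfy $0\le h_i\le c_1\sqrt s$ and $|a_i|+h_i\le1-\kappa$. For $w\in\{\pm1\}^M$ put $a(w)=(a_i+w_ih_i)_i$. Let
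\[
d\ge\max\{1,\ \log N,\ 2^{-1/s}M\}.
\]
For each $w$, let $S_w$ be an $N\times N$ degree-$d$ square with $\EE_{\mu_{a(w)}}\Tr S_w\le1$, and set
\[
F(z)=\EE_w\Big[\frac{\mu_{a(w)}(z)}{\mu_a(z)}S_w(z)\Big].
\]
Then there is a degree-$Cd$ square $S$ with $\EE_{\mu_a}\Tr S\le1$ and $\|F-S\|_{L^2(\mu_a)}\le e^{-d}$.
\end{lemma}

\begin{proof}
Write $S_w=R_wR_w^\top$ with $R_w=\sum_{|J|\le d}\chi_{a(w),J}R_{w,J}$. Index the basis of $(\RR^2)^{\otimes M}$ by subsets of $[M]$. Let $\tau_w\succeq0$ be the matrix on $(\RR^2)^{\otimes M}\otimes\RR^N$ with blocks $\theta'^{(|J|+|J'|)/2}R_{w,J}R_{w,J'}^\top$. Then
\[
S_w(z)=\tau_w\Big[\bigotimes_i\phi'_{a_i+w_ih_i}(z_i)\Big],\qquad(\Tr\tau_w^p)^{1/p}\le\Tr\tau_w\le\theta'^d.
\]

We eliminate the $w_i$ one at a time. Put $\tau^{(0)}(w)=\tau_w$. Obtain $\tau^{(i)}(w_{>i})$ from the two matrices $\tau^{(i-1)}(\pm1,w_{>i})$ by applying Lemma~\ref{lem:bit} to the $i$th tensor factor, with all other factors absorbed into $\RR^N$. The vectors evaluated in the other factors do not depend on $w_i$. So by induction
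\[
\tau^{(i)}(w_{>i})\Big[\bigotimes_{j\le i}\phi_{a_j}(z_j)\otimes\bigotimes_{j>i}\phi'_{a_j+w_jh_j}(z_j)\Big]=\EE_{w_{\le i}}\Big[\prod_{j\le i}\frac{\mu_{a_j+w_jh_j}(z_j)}{\mu_{a_j}(z_j)}\,S_w(z)\Big].
\]
The final matrix $\tau=\tau^{(M)}$ therefore satisfies
\[
F(z)=\tau\Big[\bigotimes_i\phi_{a_i}(z_i)\Big],\qquad(\Tr\tau^p)^{1/p}\le(1+2^{-1/s})^M\theta'^d\le(e\theta')^d.
\]

Factor $\tau$ so that its blocks are $\theta^{(|J|+|J'|)/2}R_JR_{J'}^\top$. Then $F=RR^\top$ with $R=\sum_J\chi_{a,J}R_J$. Let $\Xi$ be block diagonal with blocks $2^{-|J|}\Id$, and let $p'=p/s$ be the exponent dual to $p$. Then
\[
\Tr\Xi^{p'}=N(1+2^{-p'})^M\le e^{2d}.
\]
Since $\theta/2=9K$, H\"older's inequality gives
\[
\sum_J(9K)^{|J|}\|R_J\|_F^2=\Tr(\tau\Xi)\le(e^3\theta')^d.
\]

Let $R'$ be the part of $R$ of degree at most $Cd$, and put $S=R'R'^\top$. By Parseval's identity, $\EE_{\mu_a}\Tr S\le\EE_{\mu_a}\Tr F\le1$. By \eqref{eq:hyper},
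\[
\|F-S\|_{L^2}\le\big(\|R\|_{L^4}+\|R'\|_{L^4}\big)\|R-R'\|_{L^4}\le2(e^3\theta')^d\,3^{-Cd/2}.
\]
This is at most $e^{-d}$ if $C$ is large enough in terms of $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

Choose $\kappa$ with $(1-2\kappa)^2>\rho$, and let $C$ be as in Lemma~\ref{lem:round}. For $j\ge1$ set
\[
d_j=C^{-j}M,\qquad s_j=\frac1{j\log_2C},\qquad h^{(j)}=c_1\sqrt{s_j}.
\]
Then $2^{-1/s_j}M=d_j$. The degrees $d_j$ decrease geometrically, while $\sum_j(h^{(j)})^2$ diverges. Choose $j_0\ge2$ with $C^{1-j_0}\le\eta$.

\medskip\noindent
\emph{The martingale.} Define a scalar random walk by $\xi_{j_0}=0$ and
\[
\xi_{j+1}=\xi_j+w_j\,h^{(j)}\,\one\{|\xi_j|\le1-2\kappa\},
\]
where the $w_j$ are independent uniform signs. Since $h^{(j)}\le\kappa$, the walk stays in $[-1+\kappa,1-\kappa]$. It is frozen once $|\xi_j|>1-2\kappa$, so for any $j_1>j_0$,
\[
1\ge\EE\xi_{j_1}^2\ge\PP[|\xi_{j_1}|\le1-2\kappa]\sum_{j_0\le j<j_1}(h^{(j)})^2.
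\]
Hence we can fix $j_1$, depending only on $\rho$ and $\eta$, such that $\rho_1:=\EE\xi_{j_1}^2\ge\rho$. Put $c_0=C^{-j_1}/2$.

Let $a^{(j)}\in\RR^M$ consist of $M$ independent copies of $\xi_j$. Let $Q'=\noise_{\rho/\rho_1}Q$. For each possible value $a$ of $a^{(j)}$, define
\[
Q_{j,a}(z):=\EE\Big[\frac{\mu_{a^{(j_1)}}(z)}{\mu_a(z)}\sum_y\mu_{a^{(j_1)}}(y)Q'(y)\ \Big|\ a^{(j)}=a\Big].
\]
Since $\EE[(1+\xi_{j_1}z_i)(1+\xi_{j_1}y_i)]=1+\rho_1z_iy_i$, we have
\[
Q_{j_0,0}=\noise_{\rho_1}Q'=\noise_\rho Q.
\]

\medskip\noindent
\emph{Backward induction.} We claim that for $j_0\le j\le j_1$ and each possible $a$, there is a degree-$d_{j-1}$ square $S_{j,a}$ with
\[
\EE_{\mu_a}\Tr S_{j,a}\le1,\qquad\|Q_{j,a}-S_{j,a}\|_{L^2(\mu_a)}\le(j_1-j)e^{-2c_0M}.
\]
For $j=j_1$, the function $Q_{j,a}$ is a constant positive semidefinite matrix of trace at most $1$, and we take $S_{j,a}=Q_{j,a}$.

For $j<j_1$, put $h_i=h^{(j)}\one\{|a_i|\le1-2\kappa\}$. In the notation of Lemma~\ref{lem:round},
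\[
Q_{j,a}(z)=\EE_w\Big[\frac{\mu_{a(w)}(z)}{\mu_a(z)}Q_{j+1,a(w)}(z)\Big].
\]
This is a conditional expectation given $z$, under the law in which $w$ is uniform and $z\sim\mu_{a(w)}$. So replacing each $Q_{j+1,a(w)}$ by $S_{j+1,a(w)}$ changes it by at most $(j_1-j-1)e^{-2c_0M}$ in $L^2(\mu_a)$. Apply Lemma~\ref{lem:round} with $s=s_j$ and $d=d_j$. Its hypothesis holds for large $M$, because $d_j\ge2c_0M\ge\log N$. We obtain a square of degree $Cd_j=d_{j-1}$, at an additional error of at most $e^{-d_j}\le e^{-2c_0M}$. This proves the claim.

At $j=j_0$ the measure is uniform, the degree is $d_{j_0-1}\le\eta M$, and the error is at most $j_1e^{-2c_0M}\le e^{-c_0M}$ for large $M$. \qed

\section{Upper Bound at Linear Degree}\label{sec:upper}

We now show that the ranges in Theorem~\ref{thm:main} and Corollary~\ref{cor:sos} cannot be enlarged for non-negative PCA.

\begin{theorem}\label{thm:upper}
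For every $\gamma>0$ there is $\eps>0$ such that $\SOS_{\lfloor\gamma n\rfloor}(W)\le2-\eps$ with high probability. Consequently, for every $c>0$, some relaxation of $\cX^+$ of size at most $e^{cn}$ has value bounded away from $2$ with high probability.
\end{theorem}

We say that $f\ge f'$ has a \emph{degree-$D$ proof} if $f-f'$ is a sum of polynomials of the forms $q^2\prod_{i\in S}x_i$ and $(\|x\|^2-1)q$, each of degree at most $D$. This implies $\pE f\ge\pE f'$ under \eqref{eq:sos}. Proofs of non-negativity can be multiplied, and their degrees add. The main tool is the following certificate on a block of coordinates. It uses multinomial weights, as in the classical theorems of Bernstein and P\'olya.

\begin{lemma}\label{lem:block}
Let $I\subseteq[n]$ have size $k$. Let $\Pi$ be an orthogonal projector on $\RR^I$ with $\|\Pi y\|\le0.8\|y\|$ for all $y\ge0$, and let $x_I$ denote the restriction of $x$ to $I$. For all positive integers $q$ and $\ell$, the inequality
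\[
\|\Pi x_I\|^2\le0.9\|x_I\|^2+18/\ell+2/q^2
\]
has a proof of degree $680kq+2\ell$.
\end{lemma}

\begin{proof}
Put $u=\|x_I\|^2$ and $r=170k$. Both $u$ and $1-u$ are sums of squares modulo $\|x\|^2-1$. By the Markov--Luk\'acs theorem, a polynomial in $u$ of degree $e$ that is non-negative on $[0,1]$ therefore has a proof of non-negativity of degree $2e$.

For $y\ge0$ and all $x_I$, we have $\|\Pi x_I\|\le0.8\|x_I\|+1.8\|x_I-y\|$. Hence $\|\Pi x_I\|^2\le0.8u+17\|x_I-y\|^2$. This quadratic inequality holds on all of $\RR^I$, so it has a degree-$2$ proof. For $y_i>0$,
\[
\Big(\frac{x_i^4}{y_i^2}-2x_i^2+y_i^2\Big)-(x_i-y_i)^2=\frac{(x_i-y_i)^2(x_i^2+2x_iy_i)}{y_i^2}.
\]
So for strictly positive $y$ we have a degree-$4$ proof of
\begin{equation}\label{eq:chi}
\|\Pi x_I\|^2\le0.8u+17\Big(\sum_{i\in I}\frac{x_i^4}{y_i^2}-2u+\|y\|^2\Big).
\end{equation}

Fix $\nu>0$. For each multi-index $\alpha$ on $I$ with $|\alpha|=r$, take $y_i^2=\nu(\alpha_i+1)/(r+1)$, so that $\|y\|^2\le(1+k/r)\nu$. Multiply \eqref{eq:chi} by $\binom r\alpha x^{2\alpha}$ and sum over $\alpha$. These weights sum to $u^r$. Also
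\[
\sum_\alpha\binom r\alpha\frac{r+1}{\alpha_i+1}x_i^2x^{2\alpha}=\sum_\alpha\binom{r+1}{\alpha+e_i}x^{2(\alpha+e_i)},
\]
which is $u^{r+1}$ minus a sum of squares. We obtain a degree-$(2r+4)$ proof of
\[
u^r\|\Pi x_I\|^2\le u^r\big(0.8u+17u^2/\nu-34u+17.1\,\nu\big).
\]
Next take $\nu_j=(j+1)/(\ell+1)$, multiply by $b_j=\binom\ell ju^j(1-u)^{\ell-j}$, and sum over $0\le j\le\ell$. On $[0,1]$ we have $\sum_jb_ju/\nu_j\le1$ and $\sum_jb_j\nu_j\le u+1/\ell$. This gives a degree-$(2r+2\ell+4)$ proof of
\[
u^rf\ge0,\qquad\text{where }f:=0.9u+18/\ell-\|\Pi x_I\|^2.
\]

It remains to remove the factor $u^r$. Let $F$ be the Fej\'er polynomial of degree $q-1$, defined by $F(\sin^2t)=\sin^2(qt)/(q^2\sin^2t)$. It satisfies $F(0)=1$, and on $[0,1]$ it satisfies $0\le F\le1$ and $uF(u)\le q^{-2}$. Put
\[
\Psi(u)=\sum_{j=r}^{2r}\binom{2r}j(1-F(u))^jF(u)^{2r-j}.
\]
Then $\Psi/u^r$ is a polynomial that is non-negative on $[0,1]$. Markov's inequality for a binomial variable gives $0\le1-\Psi\le2F$ there. Now write
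\[
f+\frac2{q^2}=\frac\Psi{u^r}\cdot u^rf+(1-\Psi)(f+u)+\Big(\frac2{q^2}-u(1-\Psi)\Big).
\]
Since $f+u$ is a sum of squares, each of the three terms has a proof of non-negativity of degree at most $4rq+2\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix a large integer $L$, and partition $[n]$ into $L$ blocks of sizes $\lfloor n/L\rfloor$ or $\lceil n/L\rceil$. Let $d=\lfloor n/(500L)\rfloor$, and let $V$ be the span of the top $d$ eigenvectors of $W$. We may realize $V$ as the column space of a standard Gaussian matrix $H\in\RR^{n\times d}$. For a block $I$ of size $k$, let $H_I$ consist of the corresponding rows, and let $\Pi_I$ project onto the column space of $H_I$.

Gordon's form of Chevet's inequality \cite[Section 8.7]{Ver} bounds $\EE\sup y^\top H_Iv$, over $y$ and $v$ in given sets of unit vectors, by the sum of the Gaussian widths of the two sets. The non-negative unit vectors in $\RR^k$ have width at most $\sqrt{k/2}$. By concentration and the bound on the least singular value, with high probability every block and every unit $y\ge0$ satisfy
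\[
\|\Pi_Iy\|\le\frac{\|H_I^\top y\|}{\sigma_{\min}(H_I)}\le\frac{\sqrt{k/2}+\sqrt d}{\sqrt k-\sqrt d}+o(1)<0.8.
\]

Apply Lemma~\ref{lem:block} to each block with $\ell=900L$ and $q=\lceil10\sqrt L\rceil$. The degree is $O(n/\sqrt L+L)$, which is at most $\lfloor\gamma n\rfloor$ if first $L$ and then $n$ is large. The projector $\Pi_V$ onto $V$ satisfies $\Pi_V\preceq\bigoplus_I\Pi_I$. Hence every feasible $\pE$ has
\[
\pE[x^\top\Pi_Vx]\le0.9+18L/\ell+2L/q^2\le0.94.
\]
Since $W\preceq\lambda_{n-d}\Id+(\lambda_n-\lambda_{n-d})\Pi_V$, we conclude that
\[
\SOS_{\lfloor\gamma n\rfloor}(W)\le0.94\,\lambda_n+0.06\,\lambda_{n-d}.
\]
The right side converges in probability to a constant less than $2$. The statement about size follows from the count in the proof of Corollary~\ref{cor:sos}.
\end{proof}

\begin{question}[Dependence on $\eps$]
Our results identify the scale of the size and degree needed to improve on the spectral bound, but the constant $c(\eps)$ in Theorem~\ref{thm:main} is extremely small. Does $\SOS_{\lfloor\gamma n\rfloor}(W)$ converge for each fixed $\gamma>0$, and how does its distance from $2$ behave as $\gamma\to0$?
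\end{question}

\end{document}
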